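\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{{\Large{\bf On the Brumer--McGuinness conjecture}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove unconditionally that the inequality $0<|x^3-y^2|\le X$ has
$cX^{5/6}+O(X^{0.83})$ integer solutions, with an explicit $c>0$. This settles the
conjecture of Brumer and McGuinness on the number of elliptic curves over $\Q$
with bounded minimal discriminant.
\end{abstract}

\bigskip

Brumer and McGuinness \cite{BM} conjectured that the number $\mathcal N_\pm(X)$ of
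isomorphism classes of elliptic curves over $\Q$ whose minimal discriminant satisfies
$0<\pm\Delta\le X$ is asymptotic to $\alpha_\pm X^{5/6}/\zeta(10)$, where
$$ \alpha_\pm=\frac{\sqrt3}{10}\int_{\pm1}^\infty\frac{du}{\sqrt{u^3\mp1}} $$
(see also \cite{Wat}). Since $1728\Delta=c_4^3-c_6^2$, this is a question about the integer
solutions of
\begin{equation}\label{ineq}
0<|x^3-y^2|\le X.
\end{equation}
The main term comes from the area of this region, and the problem is to show that its
unbounded part contains few lattice points. By the modern form of Hall's conjecture
\cite{Hall}, all solutions should satisfy $x\ll X^{2+\varepsilon}$. Danilov \cite{Dan}
showed that the exponent $2$ cannot be lowered, and Dujella \cite{Duj} found polynomial
families which come arbitrarily close to it. The known upper bounds are exponential.
Improving on Baker and Stark, Pasten \cite[Theorem 1.1]{Pas} proved that
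\begin{equation}\label{pasten}
\log\max(|x|,|y|)\ll |k|^{1/2}(\log 2|k|)^4
\end{equation}
for all integers $x,y$ with $k=x^3-y^2\ne0$.

Mordell's correspondence with binary cubic forms leads to the classical estimate
$\mathcal N_\pm(X)\ll X$ (see \cite{CK} for its history). More is known if $x$ is restricted.
Extending work of Elkies \cite{Elk}, Young \cite[Theorem 1.1]{You} proved that the number
of solutions of (\ref{ineq}) with $N\le x<2N$ is
\begin{equation}\label{young}
O_\varepsilon(XN^{-1/2}+N^{1/2+\varepsilon}).
\end{equation}
Recently Chan and Koymans \cite{CK} obtained the bound
$O_\varepsilon(N^\varepsilon(X^{2/3}+X^{1/6}N^{1/4}))$ for $N\ge X^{2/3}$. It gives the
conjectured formula for the curves with $c_4\le X^{8/3-\varepsilon}$, and so for all curves
if Hall's conjecture is true. They record that, without any hypothesis, even
$\mathcal N_\pm(X)=o(X)$ was an open problem.

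Here we count all solutions of (\ref{ineq}), with no hypothesis and no restriction on $x$.

\begin{theorem}\label{tm1}
Let $\Gamma$ be a coset of a subgroup of finite index $m$ in $\Z^2$. The number of
$(x,y)\in\Gamma$ with $0<\pm(x^3-y^2)\le X$ is
$$ \frac{4\sqrt3\,\alpha_\pm}{m}\,X^{5/6}+O_\Gamma(X^{0.83}). $$
Moreover, only $O(X^{0.83})$ integer solutions of {\rm(\ref{ineq})} have $x>X^{2/3}$.
\end{theorem}

\begin{corollary}\label{cor1}
We have $\displaystyle \mathcal N_\pm(X)=\frac{\alpha_\pm}{\zeta(10)}X^{5/6}+O(X^{0.83})$.
\end{corollary}

The deduction is the same as in \cite{CK}. By Kraus \cite{Kra}, the pairs $(c_4,c_6)$ of
integral Weierstrass equations are those with $c_4^3\ne c_6^2$ in $144$ cosets of
$576\Z\times864\Z$. By Theorem \ref{tm1}, there are $\alpha_\pm X^{5/6}+O(X^{0.83})$ such pairs with
$0<\pm\Delta\le X$. Each is obtained from a unique minimal pair by scaling with $(d^4,d^6)$,
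$d\ge1$, and M\"obius inversion gives the result.

\begin{corollary}\label{cor2}
The number of monogenic cubic fields with absolute discriminant at most $X$ has order of
magnitude $X^{5/6}$.
\end{corollary}

The lower bound is due to Bhargava, Shankar and Wang \cite[Corollary 1.3]{BSW}, who
conjectured that its exponent is optimal. For the upper bound, attach to $z^3+az^2+bz+c$,
of discriminant $\Delta$, the integers $x=4(a^2-3b)$ and $y=4(2a^3-9ab+27c)$. They determine
the field, and $x^3-y^2=432\Delta$.

\medskip

The small solutions are easy to count. The region $0<\pm(x^3-y^2)\le X$ has area
$4\sqrt3\,\alpha_\pm X^{5/6}$, and its part with $x>X^{2/3}$ has area $O(X^{2/3})$. Counting
the values of $y$ for each $x\le X^{2/3}$, we get the main term of Theorem \ref{tm1} with
error $O(X^{2/3})$. By (\ref{young}), the range $X^{2/3}<x<X^{1.64}$ contributes
$O(X^{0.83})$.

From now on $X$ is large, and a {\it solution} is a triple of integers $(n,x,y)$ which satisfies
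(\ref{ineq}) and
$$ y>0,\qquad T=\sqrt x\ge X^{0.82},\qquad n=\lfloor T\rfloor . $$
It remains to prove the following two statements.

\begin{proposition}\label{pr1}
For every fixed $t_0$ there are $O(X^{0.83})$ solutions with $T\le X^{t_0}$.
\end{proposition}

\begin{proposition}\label{pr2}
For some absolute constant $t_0$ there are $O(X^{0.81})$ solutions with $T\ge X^{t_0}$.
\end{proposition}

We will use the coordinates $T,r,w$ given by
\begin{equation}\label{subst}
n=T-r,\qquad x=T^2,\qquad y=T^3-wT^{-3}.
\end{equation}
Then $k=x^3-y^2=2w-w^2T^{-6}$, and a solution has $0\le r<1$ and $|w|\le X$.
The following identities show why the extra variable $n$ is useful:
\begin{align*}
P_1&=n=T-r,\\
P_2&=n^2-x=-2Tr+r^2,\\
P_3&=n^3-3nx+2y=3Tr^2-r^3-2wT^{-3},\\
P_4&=n^4-6n^2x+8ny-3x^2=-4Tr^3+r^4-8wT^{-2}+8rwT^{-3}.
\end{align*}
All four polynomials grow only linearly with $T$. They come from Mordell's cubic and quartic
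forms, and variants of them are used in \cite{Elk,CK}. We will work with polynomials of
arbitrarily large degree which have similar cancellation, and confine $r$ to a short interval.
Proposition \ref{pr1} is then proved by a version of the determinant method of Bombieri and
Pila \cite{BP} and Heath-Brown \cite{HB}, written in terms of covolumes as in Bost's slope
method \cite{Bost}. Proposition \ref{pr2} is proved with an auxiliary polynomial and a zero
estimate modelled on that of Philippon \cite{Phi}.

\bigskip

We begin with the polynomials. Give $n,x,y$ the weights $1,2,3$, and let the weight of a
polynomial be the largest weight of its terms. The substitution (\ref{subst}) embeds
$\C[n,x,y]$ in $\C[T,T^{-1},r,w]$ and preserves integrality of coefficients. It also preserves
weights, if $T^ir^aw^j$ has weight $i+a+6j$. By the {\it monomials} of $G$ we mean the
$T^ir^aw^j$ which occur in its expansion, and $\deg_TG$ is the largest $i$ among them. Put
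$$ \partial=\partial_n=-\partial_r,\qquad
E=n\partial_n+2x\partial_x+3y\partial_y=T\partial_T+r\partial_r+6w\partial_w . $$
For positive integers $I,M$, let $U(I,M)$ be the space of $G\in\C[n,x,y]$ of weight at most $M$
with $\deg_TG\le I$. It is stable under $\partial$ and $E$. Let $\mathcal B_I$ be the set of
those $x^b$ and $x^by$ which have weight at most $I$. It has $I$ elements, of weights
$0,2,3,\dots,I$.

\begin{lemma}\label{l1}
If $G\ne0$, then $\deg_TG\ge0$, with equality only for $G\in\C[k]$. Also,
$\dim U(I,M)\le I(M+1)(M/6+1)$.
\end{lemma}

\begin{proof}
The elements $x^b,x^by$ form a basis of $\C[x,y]$ over $\C[k]$, and their $T$-degrees are
$0,2,3,\dots$, each occurring once. Hence a nonzero $g\in\C[x,y]$ has
$\deg_Tg\in\{0,2,3,\dots\}$, and $\deg_Tg\le I$ means that $g$ is in the $\C[k]$-span of
$\mathcal B_I$. Let $G$ have degree $a$ in $n$ and leading coefficient $g$. Then
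$\deg_TG\ge\deg_T\partial^aG=\deg_Tg\ge0$, and counting the possible leading terms gives the
bound for the dimension. If $\deg_TG=0$, then $g\in\C[k]$. If also $a\ge1$, then
$\partial^{a-1}G=a!\,gn+g_1(x,y)$ has $T$-degree $0$. This forces $\deg_Tg_1=1$, which is
impossible.
\end{proof}

Let $D$ be the derivation with $Dn=-x$, $Dx=-2y$, $Dy=-3x^2$. For a given $I$ and
$f\in\mathcal B_I$, put
$$ P_{f,a}=(D+In)^af\in\Z[n,x,y]. $$
This polynomial is homogeneous, its weight exceeds that of $f$ by $a$, and its leading term in
$n$ is $I^afn^a$. For $I=f=1$ we write $P_a$, in agreement with the examples above.

Let $\wp,\zeta,\sigma$ be the Weierstrass functions with invariants $g_2=0$, $g_3=4k$, and write
$x=\wp(u)$, $y=-\wp'(u)/2$, $n=\zeta(u)-v$. In the coordinates $u,v,k$ we have $D=\partial_u$.
The function $\varphi=\sigma^If(\wp,-\wp'/2)$ is entire in $u$ and $k$, and $\zeta=\sigma'/\sigma$
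gives
\begin{equation}\label{gen}
P_{f,a}=\sigma(u)^{-I}\,\frac{\partial^a}{\partial z^a}\Big(\varphi(u+z)e^{-Ivz}\Big)\Big|_{z=0}.
\end{equation}

\begin{lemma}\label{l2}
We have $\deg_TP_{f,a}\le I$. There is a constant $C=C(I)$ such that, for $M\ge\max(a,C)$,
$$ |P_{f,a}|\le C^M\qquad\mbox{when }\ |T|=1,\ |r|\le2,\ |w|\le M^{-3}/3. $$
\end{lemma}

\begin{proof}
If $r$ and $w\ne0$ are fixed and $T\to\infty$, then $k\to2w$, $u\sim1/T$ and $v\to r$. So
(\ref{gen}) is $O(T^I)$, which is the first claim.

For $|k|=1$ the usual growth estimate for $\sigma$ gives $|\varphi(z)|\le C_1e^{C_1|z|^2}$, with
$C_1=C_1(I)$. Since $\sigma(z;k)=\lambda\sigma(z/\lambda;\lambda^6k)$, taking $\lambda=\sqrt M$ we get
$$ |\varphi(z)|\le C_1M^{I/2}e^{C_1|z|^2/M} $$
for $|k|=M^{-3}$, and then for $|k|\le M^{-3}$ by the maximum principle. In the stated region
$|k|\le M^{-3}$, $u=1/T+O(M^{-3})$, $v=O(1)$ and $|\sigma(u)|\ge1/2$. Now apply Cauchy's
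inequality to (\ref{gen}) on the circle $|z|=M$, and use $a!\le M^a$.
\end{proof}

If $Z\subset\C^3$ is an irreducible curve, let $\deg_Zf$ be the number of poles of $f$ on the
smooth projective model of $Z$, counted with multiplicity.

\begin{lemma}\label{l3}
Suppose that $k$ is not identically zero on $Z$, and let $e=\deg_Zk$.

{\rm(a)} We have $e\ne1$.

{\rm(b)} If $e=0$, then $\deg_ZP_a\ge a$ for all $a\ge1$ with at most one exception.

{\rm(c)} If $e=2$ and $Z$ contains three solutions, then $\deg_Zf\ge2$ for some linear
combination $f$ of $P_1,P_2,P_3$.
\end{lemma}

\begin{proof}
(a) If $e=1$, then $x,y$ are rational functions of $k$. The map
$\lambda\mapsto(x(\lambda^6)/\lambda^2,y(\lambda^6)/\lambda^3)$ to the elliptic curve
$y^2=x^3-1$ must be constant. This forces $x=y=0$, which is absurd.

(b) If $n$ has a pole at a place where $x$ is finite, the claim holds because $P_a$ is monic of
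degree $a$ in $n$. Otherwise $Z$ dominates the elliptic curve $y^2=x^3-k$, and the differential
$n\,du=-n\,dx/(2y)$ has poles only above the origin. If $v=\zeta(u)-n$ were regular at all
places above the origin, all the residues would be positive, contradicting the residue theorem.
So at some place $u$ has a zero and $v$ has a pole. There (\ref{gen}) gives
$$ P_a=(-v)^{a-1}(a\zeta(u)-v)+O(v^{a-2}/u). $$
The leading terms of $a\zeta(u)$ and $v$ cancel for at most one $a$. For every other $a$ the
first summand dominates, and it has a pole of order at least $a$.

(c) Suppose not. Then $P_1,P_2,P_3$ are linear polynomials in one function of degree $1$ on $Z$.
The function $x$ is not constant, since $|y-T^3|<1$ for a solution. If $n$ were constant, then
$x$ and $y$ would be linear, and $e=3$. So we may take $n$ as the parameter. Then $x=z^2+a$,
where $z=n+b$ and $a,b\in\Q$, and $y$ is a monic cubic in $z$. Since $x^3-y^2$ is quadratic,
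$y=z^3+\frac32az$. It follows that $z^3-3xz+2y=0$, so at a solution $z$ and $a$ are integers.
But then $4k=a^2(3x+a)\ne0$ gives $4|k|\ge x\ge X^{1.64}$, a contradiction.
\end{proof}

\bigskip

We turn to Proposition \ref{pr1}. It is enough to show that there are $O(X^{0.8295}\log X)$
solutions with $T_0\le T<2T_0$, uniformly for $X^{0.82}\le T_0\le X^{t_0}$. By compactness we may
let $X\to\infty$ along a sequence for which $T_0=X^{t+o(1)}$, with a fixed $t\ge0.82$. Implied
constants may depend on $t$ and on the other fixed parameters, but not on $X$ or on the boxes
defined next.

Fix $0<\rho<1$, and let $\delta$ be the largest power of $2$ not exceeding $X^{-\rho}$. A {\it box}
is the set of solutions with $T_0\le T<2T_0$ and $r_0\le r<r_0+\delta$, where
$r_0\in\delta\Z\cap[0,1)$. Let $\|G\|$ be the Euclidean norm of the vector of coefficients of $G$,
written as a Laurent polynomial in
\begin{equation}\label{scaled}
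T/T_0,\qquad (r-r_0)/\delta,\qquad w/X.
\end{equation}
For polynomials of bounded weight we have $|G|\ll\|G\|$ on the box and
$\|G_1G_2\|\asymp\|G_1\|\,\|G_2\|$. The monomials of $P_a$ satisfy $i\le1$ and $i+6j\le a$, and
therefore
\begin{equation}\label{Pa}
it+j<a/2,\qquad it+2j<2a/3\qquad\mbox{if }a>3t.
\end{equation}

\begin{lemma}\label{l4}
Fix $0<\varepsilon<s$ and positive integers $d,B$, and let $X$ be large. Suppose that an irreducible
curve $Z$ of degree at most $d$ contains at least $X^s$ solutions of a box. Then there is a set
$\Sigma_Z$ of $\gg X^\varepsilon$ of these solutions such that
\begin{equation}\label{arc}
|\det(G_i(Q_j))|\ll X^{-(s-\varepsilon)m(m-1)/2}\,\|G_1\|\cdots\|G_m\|
\end{equation}
for $m\le B$, all $G_1,\dots,G_m$ of weight at most $B$, and all $Q_1,\dots,Q_m\in\Sigma_Z$.
A polynomial of weight at most $B$ which vanishes on $\Sigma_Z$ vanishes on $Z$.
Moreover, $s\le1/2$.
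\end{lemma}

\begin{proof}
In the coordinates (\ref{scaled}), the points of $Z$ in $[1,2]\times[0,1]\times[-1,1]$ form a
semialgebraic set of dimension at most $1$ and bounded complexity. By the Yomdin--Gromov theorem
\cite{Gro,PW}, such a set is the union of $O(1)$ images of $C^B$ maps on $(0,1)$ whose derivatives of
orders $1,\dots,B$ are bounded by $1$. Cut $(0,1)$ into $\lceil X^{s-\varepsilon}\rceil$ equal
intervals, and let $\Sigma_Z$ be the set of solutions on the arc which contains most of them. On
this arc the derivatives of $G_i$ are $O(\|G_i\|)$. Passing to divided differences extracts a
Vandermonde determinant and proves (\ref{arc}). The next assertion is B\'ezout's theorem.

By Lemma \ref{l3} and (\ref{Pa}), either $g=k$ or $g=P_a$, with a suitable $3t<a\le3t+2$,
satisfies $e:=\deg_Zg>0$ and $\|g\|\ll X^{e/2}$. Choose a basis $b_1,\dots,b_e$ of $\C(Z)$ over
$\C(g)$ consisting of products of fewer than $e$ factors $n,x,y$. The $eJ$ polynomials $g^jb_l$,
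$0\le j<J$, are independent on $Z$. If $B$ is large enough, one of their determinants (\ref{arc})
is thus a nonzero integer. Hence
$$ (s-\varepsilon)e^2J^2/2\le e^2J^2/4+O(J). $$
If $s>1/2$, this is false for small $\varepsilon$ and large $J$.
\end{proof}

For a small $\varepsilon>0$, let $\nu(G)$ be the maximum of $it+2j+\varepsilon(i+a+6j)$ over the
monomials of $G$. Then $\nu(G_1G_2)=\nu(G_1)+\nu(G_2)$. By Lemma \ref{l1}, $\nu(G)$ is at least
$\varepsilon$ times the weight of $G$, and $\nu(G)\ge t$ unless $G\in\C[k]$. Put
$$ W(V)=\{G\in\C[n,x,y]:\nu(G)\le V\},\qquad h(V)=\dim W(V). $$
These spaces are defined over $\Q$ and do not depend on $X$, and $h(V)=O_\varepsilon(V^3)$ for
$V\ge1$. In error terms $O(\varepsilon)$ below, the constant depends only on $t$ and $\rho$.

Let $\omega=\sqrt{1-1/(3t)}$. We claim that
\begin{equation}\label{dim}
\liminf_{V\to\infty}\frac{h(V)}{V^3}\ge R_0-O(\varepsilon),\qquad\mbox{where }\
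R_0=\frac{(1+\omega)^2}{4t}.
\end{equation}
Define $V'$ and $M$ by $V'=V-\varepsilon M$ and $M=V'/(t(1-\omega))$. The homogeneous polynomials of
weight $m\le M$ form a space of dimension $m^2/12+O(M)$. Such a polynomial lies in $W(V)$ if its
coefficient of $T^{m-a-6j}r^aw^j$ vanishes whenever $ta+(6t-2)j<tm-V'$. This amounts to
$(m-V'/t)_+^2/(12\omega^2)+O(M)$ conditions, where $z_+=\max(z,0)$. Since $M-V'/t=\omega M$,
summation over $m$ gives
$$ h(V)\ge\frac{(1-\omega)M^3}{36}+O(M^2)=R_0V'^3+O(V^2), $$
and (\ref{dim}) follows.

We also need to know the size of $W(V)$ on a curve. Put
$$ \theta=3/2\ \mbox{ for }t\le4/3,\qquad \theta=2/t\ \mbox{ for }4/3\le t\le2,\qquad
\theta=1\ \mbox{ for }t\ge2. $$
We have $\nu(k)=2+6\varepsilon$, and $\nu(P_a)\le t+3\varepsilon$ for $a\le3$. So, by Lemma \ref{l3} and
(\ref{Pa}), for every irreducible curve $Z$ containing three solutions there is a nonconstant $f$ of
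bounded weight with $\deg_Zf\ge\theta'\nu(f)$, where $\theta'=\theta-O(\varepsilon)$. Multiplying the
powers of $f$ by a basis of $\C(Z)$ over $\C(f)$, chosen as in the last proof, we get
\begin{equation}\label{restr}
\dim W(V)|_Z\ge\theta'V-O(1),
\end{equation}
uniformly for curves of bounded degree.

The next lemma is the main step. For $s=0$ it covers a box by curves. For $s>0$ it says that
curves with many solutions can be controlled in longer boxes. For each box choose, by Dirichlet's
theorem, coprime integers $p,q$ with $1\le q\le\delta^{-1/2}$ and $|qr_0-p|\le\delta^{1/2}$.

\begin{lemma}\label{l5}
Fix $d$ and $0\le s\le1/2$, and suppose that
\begin{equation}\label{cond}
\rho_0\Big(1+\frac{\rho}{8t}-\frac{s\theta}{4}\Big)^3<\rho,\qquad\mbox{where }\
\rho_0=\frac{128}{81(1+\omega)^2}.
\end{equation}
Let $\mathcal S$ be a subset of a box. If $s>0$, assume that each element of $\mathcal S$ lies on an
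irreducible curve of degree at most $d$ which contains at least $X^s$ solutions of the box. Then
$\mathcal S$ is covered by $O(\delta^{-1/2}/q)$ irreducible curves of bounded degree.
\end{lemma}

\begin{proof}
By {\it pieces} we mean the curves in the hypothesis if $s>0$, and the points of $\mathcal S$ if
$s=0$. We will fix a small $\varepsilon$, then a large $V$, and then let $X\to\infty$. We use
Lemma \ref{l4} with $B$ large in terms of $V$ and $\varepsilon$, and for a point $Z$ we put
$\Sigma_Z=\{Z\}$. On $W(V)$, vanishing on a piece $Z$ is equivalent to vanishing on $\Sigma_Z$, so it
is a condition defined over $\Q$. Put
$$ \eta=\rho/2+\varepsilon,\qquad s'=(s-\varepsilon)_+,\qquad \Lambda=W(V)\cap\Z[n,x,y]. $$

We claim that the following situation is impossible.

\smallskip
\noindent$(*)$ {\it The elements of $W(V)$ which vanish on a certain set of pieces are exactly the
multiples of $F$ in $W(V)$. Here either $F=0$, or $F\in\Lambda$ is nonconstant, irreducible over
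$\Z$, and $\|F\|\ge X^{-\eta}$.}
\smallskip

To prove this, we estimate the covolume of $\Lambda$ for the norm $\|\cdot\|$ from both sides.
A fixed basis of $\Lambda$ has bounded coefficients with respect to the $T^i(r-r_0)^aw^j$, and only
terms with $z:=V-it-2j\ge0$ occur. Such a term has norm $X^{V-z-j-\rho a+o(1)}$. By the
Cauchy--Binet formula, the covolume is at most a constant times the product of the $h(V)$ largest
of these norms. So, for any $\gamma\ge0$, it is at most $X^{A_1+o(1)}$, where
$$ A_1=\sum_{i,a,j}\big((1+\gamma)V-z-j-\rho a\big)_+-\gamma Vh(V). $$
The sum is over the integer triples with $z,a,j\ge0$. It is asymptotic to
$(1+\gamma)^4V^4/(24\rho t)$ as $V\to\infty$.

Now assume $(*)$. At most $h(V)$ of the pieces, say $Z_1,\dots,Z_L$, suffice to give the same
property. For $V'\le V$ and $\mu\ge0$, let $W_{\mu,l}(V')$ be the space of the products
$F^\mu G\in W(V')$ such that $G$ vanishes on $Z_1,\dots,Z_l$. If $F=0$, only $\mu=0$ is used. By
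$(*)$ we have $W_{\mu,L}(V')=W_{\mu+1,0}(V')$. So these spaces form a filtration of $W(V')$, and the
numbers
$$ m_{\mu,l}(V')=\dim W_{\mu,l-1}(V')/W_{\mu,l}(V') $$
have sum $h(V')$.

Consider one graded piece of $\Lambda$, of rank $m=m_{\mu,l}(V)$, with a basis represented by
$F^\mu G_1,\dots,F^\mu G_m$. The $G_i$ belong to $\Lambda$ by Gauss's lemma, and they are
independent on $Z_l$. Hence $|\det(G_i(Q_j))|\ge1$ for some $Q_j\in\Sigma_{Z_l}$. Let $F^\mu G_i'$
be an orthonormal basis of the orthogonal complement of $W_{\mu,l}(V)$ in $W_{\mu,l-1}(V)$. Then
$\|G_i'\|\ll\|F\|^{-\mu}$, and by (\ref{arc}) the covolume of the graded piece is
$$ \frac{|\det(G_i(Q_j))|}{|\det(G'_i(Q_j))|}\gg\|F\|^{\mu m}X^{s'm(m-1)/2}. $$
This also holds for $s=0$, when $m\le1$.

We multiply these bounds over all $\mu,l$. If $0\ne F\in\Z[k]$, then $\|F\|\ge1$. If
$F\notin\Z[k]$, then $\nu(F)\ge t$, and so
$$ \sum_{\mu,l}\mu\,m_{\mu,l}(V)=\sum_{\mu\ge1}\dim W_{\mu,0}(V)\le\sum_{\mu\ge1}h(V-\mu t). $$
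Suppose that $s>0$. Two nonzero finite-dimensional spaces $H_1,H_2$ of functions on an irreducible
curve satisfy $\dim H_1H_2\ge\dim H_1+\dim H_2-1$, as one sees from the orders at a place. By
(\ref{restr}), there is $V'=V-j/\theta'-O(1)$ such that $\dim W(V-V')|_{Z_l}\ge j+1$ for every
$l$. Multiplication by $W(V-V')$ then shows that $(m_{\mu,l}(V)-j)_+\ge m_{\mu,l}(V')$.
Summing over $j\ge1$ and over $\mu,l$, we get
$$ \sum_{\mu,l}\binom{m_{\mu,l}(V)}{2}\ge\sum_{j\ge1}h\big(V-j/\theta'-O(1)\big). $$
In all cases, therefore, the covolume of $\Lambda$ is $\gg X^{A_2}$, where
$$ A_2=s'\sum_{j\ge1}h\big(V-j/\theta'-O(1)\big)-\eta\sum_{\mu\ge1}h(V-\mu t). $$

Choose $\gamma$ so that $(1+\gamma)^3=6\rho tR_0$, that is,
$\frac34(1+\gamma)=(\rho/\rho_0)^{1/3}$. Since $s\theta\le3/4$, condition (\ref{cond}) gives
$\gamma>1/12+\rho/(6t)>\eta/(4t)$. Let $R=\limsup h(V)/V^3$, which is finite, and let
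$V\to\infty$ along a sequence with $h(V)/V^3\to R$. Using (\ref{dim}), we obtain
\begin{align*}
\limsup\frac{A_1-A_2}{V^4}
&\le\frac{(1+\gamma)^4}{24\rho t}-\Big(\gamma-\frac{\eta}{4t}\Big)R-\frac{s\theta R_0}{4}+O(\varepsilon)\\
&\le R_0\Big(1+\frac{\rho}{8t}-\frac{s\theta}{4}-\frac34(1+\gamma)\Big)+O(\varepsilon).
\end{align*}
By (\ref{cond}) this is negative for small $\varepsilon$. We can thus fix $V$ with $A_1<A_2$, and
then $(*)$ is impossible for large $X$.

The case $F=0$ of the claim gives a nonzero $G\in\Lambda$ vanishing on all the pieces. Each piece
lies on a surface $F=0$, where $F\in\Lambda$ is one of the $O(1)$ nonconstant irreducible factors of
$G$. If $\|F\|\ge X^{-\eta}$, the claim gives an element of $\Lambda$, coprime to $F$, which vanishes
on the pieces lying on $F=0$. These pieces are then covered by $O(1)$ curves of bounded degree.

Finally, let $\|F\|<X^{-\eta}$. From
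$$ qE+p\partial=q\big(T\partial_T+(r-r_0)\partial_r+6w\partial_w\big)+(qr_0-p)\partial_r $$
we get $\|qEF+p\,\partial F\|\ll\delta^{-1/2}\|F\|\ll X^{-\varepsilon}$. So the integer
$qEF+p\,\partial F$ is zero at every solution of the box, and there $q$ divides $\partial F$. Also
$|\partial F|\ll\|F\|/\delta\ll\delta^{-1/2}$. Thus $\partial F$ takes $O(\delta^{-1/2}/q)$ values $c$
on the box. The polynomial $\partial F$ is not constant. For otherwise $F=bn+g(x,y)$, whose leading
term in $T$ is $T^i$, $i\ge0$, times a nonzero element of $\Z[w]$, and then $\|F\|\ge1$. Hence
$\partial F-c$ is nonzero and has smaller degree in $n$ than $F$, so it is coprime to $F$. The curves
$F=\partial F-c=0$ cover the solutions of the box which lie on $F=0$.
\end{proof}

Each $q$ belongs to $O(\delta^{-1/2})$ boxes. So Lemma \ref{l5}, applied to all boxes, produces
$O(X^\rho\log X)$ curves in total.

Condition (\ref{cond}) holds with $\rho=0.829-s$ for all $0\le s\le1/2$. Its left side is then
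convex in $s$, so it suffices to check the endpoints. The number $\rho_0$ decreases with $t$. It is
less than $0.505$ for $t\ge0.82$, and less than $0.454$ for $t\ge4/3$. So the left side is at most
$$ \begin{array}{ll}
0.505\cdot1.127^3<0.829 & \mbox{for } s=0,\\
0.505\cdot0.8627^3<0.329 & \mbox{for } s=1/2,\ t\le4/3,\\
0.454\cdot0.8956^3<0.329 & \mbox{for } s=1/2,\ t\ge4/3.
\end{array} $$

We now apply Lemma \ref{l5} successively with $s=s_i=i/2000$ and $\rho=0.829-s_i$, for
$i=0,1,\dots,1000$, starting with all solutions. At step $i$ the remaining solutions are covered by
$O(X^{0.829-s_i}\log X)$ curves of bounded degree, each attached to a box. Whenever such a curve
contains fewer than $X^{s_{i+1}}$ solutions of its box, we remove these solutions. This removes
$O(X^{0.8295}\log X)$ of them. The others satisfy the hypothesis of the next step, because the boxes
are nested. After the last step nothing remains, by Lemma \ref{l4} and $s_{1001}>1/2$. This proves
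Proposition \ref{pr1}.

\bigskip

In Proposition \ref{pr2} the exponent $t$ is unbounded, and the degree of our polynomials has to grow
with it. We compensate for this by making them vanish to high order. The maps
\begin{equation}\label{action}
(n,x,y)\mapsto(\lambda n+c,\lambda^2x,\lambda^3y),\qquad\mbox{that is,}\qquad
(T,r,w)\mapsto(\lambda T,\lambda r-c,\lambda^6w),
\end{equation}
with $\lambda\in\C^*$ and $c\in\C$, form a group. Its orbits in $xy\ne0$ are the surfaces on which
$x^3/y^2$ is constant. We call them {\it leaves}. Their tangent spaces are spanned by $\partial$ and
$E$.

Call a solution {\it primitive} if there is no integer $\lambda>1$ with $\lambda^2\mid x$ and
$\lambda^3\mid y$. A leaf contains at most one primitive solution. It is enough to prove Proposition
\ref{pr2} for primitive solutions, since we can then apply it with $X/\lambda^6$ in place of $X$ and
sum over $\lambda$.

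We choose absolute constants in the following order: a small $\varepsilon>0$, a large integer $L=3I$,
and a large $t_0$. By (\ref{pasten}), the solutions with $T\ge X^{t_0}$ fall into $O(\log X)$ ranges
$$ T_0\le T\le T_0^{1+\varepsilon},\qquad T_0=X^t,\qquad t_0\le t\ll X^{1/2}(\log X)^3. $$
A box is now given by one such range and by $r_0\le r<r_0+\delta$, where $\delta=X^{-4/5}$. We will
show that each box contains $O(1)$ primitive solutions. Put $M=\lceil Lt\rceil$ and
$Y=X^{3/2+\varepsilon}$, so that $M^3\le Y$ for large $X$. Let $\mathcal U$ be the complex region
$$ T_0/2\le|T|\le2T_0^{1+\varepsilon},\qquad|r-r_0|\le3\delta,\qquad|w|\le3X. $$

\begin{lemma}\label{l6}
There is a nonzero $G\in U(I,2M)$ with integer coefficients such that $|G|\le X^{-\varepsilon M}$ on
$\mathcal U$.
\end{lemma}

\begin{proof}
We apply the box principle to the polynomials
$$ G=\sum_{f\in\mathcal B_I}\ \sum_{a+6j\le M}c_{f,a,j}\,k^jP_{f,a},\qquad
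c_{f,a,j}\in\Z,\quad0\le c_{f,a,j}\le X^{M/9}Y^j. $$
They lie in $U(I,M+I)\subset U(I,2M)$. They are distinct, since the leading terms in $n$ of the
$k^jP_{f,a}$ are independent.

We say that a quantity has {\it exponent} $\kappa$ if it equals $X^{\kappa LM^3}$. In computing
exponents we omit errors which tend to $0$ with $\varepsilon$, $1/L$ and $1/t_0$. Write $a=\xi M$ and
$j=\beta M$, let $\Omega$ be the triangle $\xi,\beta\ge0$, $\xi+6\beta\le1$, and put
$\psi=\frac19+\frac32\beta$. The integrals of $1,\beta,\beta^2$ over $\Omega$ are
$1/12,\,1/216,\,1/2592$. So the number of our polynomials has exponent
\begin{equation}\label{many}
\frac13\int_\Omega\psi=\frac{7}{1296}>0.00540.
\end{equation}

Let $g_{i,a,j}\in\Z$ be the coefficient of $T^ir^aw^j$ in $G$, and let $g'_{i,a,j}$ be that of
$T^i(r-r_0)^aw^j$. Both vanish unless $i\le I$, $i+a+6j\le M+I$ and $|i|,a,j=O(M)$. By Lemma
\ref{l2} and Cauchy's inequality, the corresponding coefficients of $k^{j_0}P_{f,a_0}$ are at most
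$C_2^MM^{3(j-j_0)}$ in absolute value, where $C_2=C_2(I)$. They vanish for $j<j_0$, because $w$
divides $k$. As $M^3\le Y$, for large $X$ we get
$$ |g_{i,a,j}|,\ |g'_{i,a,j}|\le X^{M/9+\varepsilon M}Y^j=X^{(\psi+O(\varepsilon))M}. $$
Put $z=\frac13-(it+\frac52j)/M$. Then on $\mathcal U$ we have
\begin{equation}\label{term}
|g'_{i,a,j}T^i(r-r_0)^aw^j|\le X^{(4/9-z-4\xi/5+O(\varepsilon))M}.
\end{equation}

To each $G$ we attach a record. For a triple $(i,a,j)$ with $z<0$ we record the integer $g_{i,a,j}$.
For a triple with $z\ge0$ we record $g'_{i,a,j}$ accurately enough to determine the term in
(\ref{term}) to within $X^{-2\varepsilon M}$ on $\mathcal U$. If the right side of (\ref{term}) is
already smaller than this, we record nothing.

Every recorded triple has $it+\frac52j\ge-O(M)$. Together with $6j\le M+I-i$, this gives
$i\ge-O(L)$, and hence $\xi+6\beta\le1+O(1/t_0)$. For given $a,j$ there are $\frac52\beta L+O(1)$
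values $i\le I$ with $z<0$. For the remaining $i$, the values of $z$ form a progression with
difference $t/M=(1+O(1/M))/L$. Therefore the number of possible records has exponent at most
$$ \frac52\int_\Omega\beta\psi+\frac12\int_\Omega\Big(\frac49-\frac45\xi\Big)_+^2
=\frac{85}{31104}+\frac{155}{59049}<0.00536. $$
This is less than (\ref{many}), so two of the polynomials have the same record. In their difference
all $g_{i,a,j}$ with $z<0$ vanish. So do all $g'_{i,a,j}$ with $z<0$, since $z$ does not depend on
$a$. Each of the remaining $O(M^3)$ terms is at most $2X^{-2\varepsilon M}$ on $\mathcal U$, and the
lemma follows.
\end{proof}

We may assume that $G$ is not divisible by $k-k_0$ for any integer $|k_0|\le X$. For $|k-k_0|\ge1$ on
the part of $\mathcal U$ with $|w|=3X$, so by the maximum principle in $w$ the quotient
$G/(k-k_0)$ would also satisfy Lemma \ref{l6}.

Let $(n,x,y)$ be a solution in the box. Then $G(\lambda n+c,\lambda^2x,\lambda^3y)$ is a polynomial in
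$\lambda-1$ and $c$ with integer coefficients. By (\ref{action}), its absolute value is at most
$X^{-\varepsilon M}$ for $|\lambda-1|,|c|\le\delta$. So its coefficients of total degree
$m\le\varepsilon M$ are at most $X^{-\varepsilon M}\delta^{-m}<1$, and they vanish. In other words,
the restriction of $G$ to the leaf has a zero of order greater than $\varepsilon M$ at each solution
in the box.

\begin{lemma}\label{l7}
Let $I\ge3$ and $\varepsilon>0$, let $M$ be large in terms of $I$ and $\varepsilon$, and let
$0\ne G\in U(I,2M)$. Consider the points $Q\in\C^3$ with $xyk\ne0$ such that $k-k(Q)$ does not divide
$G$, and $G$ vanishes at $Q$ to order greater than $\varepsilon M$ along the leaf. These points lie on
$O_{I,\varepsilon}(1)$ leaves.
\end{lemma}

\begin{proof}
The space $U=U(I,2M)$ contains $1,n,x,y$, so it embeds $\C^3$ in a projective space. We measure
degrees in this embedding. Products of $d$ elements of $U$ lie in $U(dI,2dM)$, so by Lemma \ref{l1}
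the closure of $\C^3$ has degree at most $4IM^2$. B\'ezout's inequality with multiplicities
\cite[Proposition 3.3]{Phi} says that, for an ideal $\mathfrak a$ of $\C[n,x,y]$ generated by elements
of $U$,
\begin{equation}\label{bez}
\sum_Z\ell(Z)\deg Z\le4IM^2.
\end{equation}
Here $Z$ runs over the irreducible components of the zero set of $\mathfrak a$, and $\ell(Z)$ is the
length of $\C[n,x,y]/\mathfrak a$ at the generic point of $Z$. Every curve through one of our points
has degree at least $\lfloor M/3\rfloor$. This follows from $k^{\lfloor M/3\rfloor}\in U$ if $k$ is
not constant on the curve, and from Lemma \ref{l3}(b) and $P_M,P_{M+1}\in U$ otherwise.

Let $S=\lfloor\varepsilon M/3\rfloor$. For $l=0,1,2,3$, let $\mathfrak a_l$ be generated by the images
of $G$ under all products of at most $lS$ operators $\partial,E$. The zero sets of these four ideals
decrease, contain $Q$, and have dimension at most $2$. So two consecutive ones have the same
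dimension at $Q$. Thus $\mathfrak a_l$ and $\mathfrak a_{l+1}$ have a common component $Z$ through
$Q$, for some $l\le2$. By Leibniz's rule, every element of $\mathfrak a_l$ vanishes to order greater
than $S$ along the leaf at a general point of $Z$. We apply (\ref{bez}) to $\mathfrak a_l$, and
compute $\ell(Z)$ on a smooth slice transversal to $Z$ at a general point.

Suppose that $Z$ is a surface $F=0$. Then $F$ divides $G$, and $F\notin\C[k]$ by the assumption on
$Q$. By Lemma \ref{l1}, $G$ has at most $I$ such irreducible factors, counted with multiplicity. If
$x^3/y^2$ is not constant on $Z$, the leaf through a general point is transversal to $Z$. Then
$F^{S+1}$ divides $G$, which is impossible for $S\ge I$. So $Z$ is the closure of the leaf through
$Q$, and there are at most $I$ such leaves.

Suppose that $Z$ is a curve on which $x^3/y^2$ is not constant. Taking a leaf as the slice, we get
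$\ell(Z)\ge S^2/2$. Since $\deg Z\ge\lfloor M/3\rfloor$, this contradicts (\ref{bez}) for large $M$.

If $Z$ is a curve on which $x^3/y^2$ is constant, the slice meets the leaf in a smooth curve, and
$\ell(Z)\ge S$. By (\ref{bez}) there are $O(I/\varepsilon)$ such curves. If $Z$ is a point,
restriction to the leaf gives $\ell(Z)\ge S^2/2$, and there are $O(I/\varepsilon^2)$ such points. In
both cases $Z$ determines the leaf through $Q$.
\end{proof}

Since $M\ge Lt_0$, Lemma \ref{l7} applies when $t_0$ is large. Hence each of the $O(X^{4/5}\log X)$
boxes contains $O(1)$ primitive solutions. This proves Proposition \ref{pr2}, and with it Theorem
\ref{tm1}.

\bigskip

Our error term is weaker than the $O(X^{2/3+\varepsilon})$ which Chan and Koymans \cite{CK} derive
from Hall's conjecture, and we have not tried to optimize it. The proof gives no new bound for the
size of an individual solution. It does depend on the exponent $1/2$ in (\ref{pasten}), which enters
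the numerical comparison in Lemma \ref{l6} through the inequality $M^3\le Y$.

The variable $n$ has a geometric meaning. For fixed $k\ne0$, the functions $n,x,y$ are coordinates on
an open part of the universal vector extension of the elliptic curve $y^2=x^3-k$, and
$v=\zeta(u)-n$ is a coordinate on the fibre over the origin. An integral point with large $x$ is close
to the origin, and it has an integral lift with $v$ close to the fractional part of $\sqrt x$. Lemma
\ref{l1} and Lemma \ref{l3}(b) express the classical facts that this extension has no nonconstant
regular functions and contains no complete curves.

\bigskip

\begin{remark}
{\rm We do not obtain the analogous formula for curves ordered by conductor, predicted by Watkins
\cite{Wat}. However, by modularity and a theorem of Mestre and Oesterl\'e \cite{MO}, an elliptic curve
over $\Q$ of prime conductor $p$ is isogenous to one with minimal discriminant $\pm p$. So Corollary
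\ref{cor1} shows that only $O(X^{5/6})$ primes $p\le X$ are conductors of elliptic curves over $\Q$.}
\end{remark}

\end{document}
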